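\documentclass[leqno,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathrm U}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{A growth gap in every proper variety of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every non-trivial group law we find $\beta>0$ such that a finitely generated group which satisfies this law and has growth at most $\exp(r^\beta)$ is virtually nilpotent. This proves the weak form of Grigorchuk's gap conjecture in each proper variety of groups.
\end{abstract}

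\maketitle

\section{Introduction}

Let $V$ be a finite subset of a group and $V^r=\{v_1\cdots v_r\mid v_i\in V\}$. We ask how slowly $|V^r|$ can grow. Suppose that $V$ is symmetric and contains the identity. By Gromov's theorem the growth is polynomial exactly when $\langle V\rangle$ is virtually nilpotent \cite{Gromov}. Grigorchuk found groups of intermediate growth \cite{Gri84}, and conjectured that growth below $\exp(\sqrt r)$ is always polynomial. The weak form of this \emph{gap conjecture} replaces $\sqrt r$ by $r^\beta$ for some $\beta>0$, see \cite{Gri14,Gri26}.

A gap is known for residually nilpotent groups \cite{Gri89,LM}, for residually soluble groups \cite{Wilson,EM}, and for residually finite groups whose finite quotients have composition factors of bounded rank \cite{EMST}. These results rest on the structure of finite groups and say nothing about groups without finite quotients. For arbitrary groups, Shalom and Tao extended Gromov's theorem to growth $r^{(\log\log r)^c}$ \cite{ST}.

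Groups of finite exponent are a natural test. Coulon and Steenbock \cite{CS} proved that periodic quotients of torsion-free hyperbolic groups, of large odd exponent, obey the exponential estimates that Razborov \cite{Razborov} and Safin \cite{Safin} obtained for free groups. Their proof uses the hyperbolic geometry behind the construction of these quotients. Here we assume no geometry, and ask how much growth is forced by the mere existence of a law.

\subsection{Groups satisfying a law}
Let $w$ be a non-trivial element of a free group. A group $G$ \emph{satisfies the law $w$} if every evaluation of $w$ in $G$ is trivial. The word $w$ is arbitrary, and no torsion is assumed.

\begin{thm}\label{T:main}
For every non-trivial law $w$ there is $\beta>0$ with the following property. Let $V$ be a finite symmetric subset, containing the identity, of a group satisfying $w$. If
\[
|V^r|\leq \exp(r^\beta)
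\]
for all sufficiently large $r$, then $\langle V\rangle$ is virtually nilpotent.
\end{thm}

In particular, a group of superpolynomial growth $\exp(r^{o(1)})$ satisfies no law. The residually finite case of the theorem follows from \cite{EMST,Jones}. Our contribution is the opposite case, which includes all finitely generated infinite simple groups satisfying a law. There the estimate holds at every large scale, and uniformly over quotients.

\begin{thm}\label{T:nofinite}
For every non-trivial law $w$ there is $\beta>0$ with the following property. Let $G$ be a group which satisfies $w$ and has no non-trivial finite quotient. Let $V$ be a finite symmetric generating set containing the identity. There is $r_0$ such that the image $\overline V$ of $V$ in any non-trivial quotient of $G$ satisfies $|\overline V{}^r|\geq\exp(r^\beta)$ for all $r\geq r_0$.
\end{thm}

For the Burnside law this gives a product set estimate for every exponent, odd or even.

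\begin{cor}\label{C:burnside}
For every $n\geq 1$ there is $\beta>0$, and for every $m$ there is $r_0$, such that the following holds. If $V$ is a set of at most $m$ elements in a group of exponent $n$, then either $\langle V\rangle$ is finite, or $|V^r|\geq\exp(r^\beta)$ for all $r\geq r_0$.
\end{cor}

\subsection{Approximate representations}
Write $G$ as a quotient of a finitely generated free group $F$. Let $S$ consist of a basis of $F$ and its inverses, and let $|u|$ be the word length. A \emph{relation} is an element of the kernel of $F\to G$.

\begin{df}
An \emph{$R$-representation} of $G$ of dimension $N$ is a homomorphism $\rho\colon F\to\U(N)$ such that $\|\rho(u)-1\|\leq |u|/R$ in operator norm, for every relation $u$.
\end{df}

Slow growth produces non-trivial approximate representations of small dimension. This principle goes back to the proofs of Gromov's theorem in \cite{Kleiner,ST,Ozawa}. We show that a law rules them out.

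\begin{thm}\label{T:rep}
For every non-trivial law $w$ there is $\beta>0$ with the following property. Let $G$ be a finitely generated group which satisfies $w$ and has no non-trivial finite quotient. There are $K$ and $R_0$ such that, for $R\geq R_0$, every $R$-representation $\rho$ of $G$ of dimension at most $R^\beta$ satisfies $\|\rho(s)-1\|\leq K/R$ for all $s\in S$.
\end{thm}

\subsection{Strategy}
We argue by descent. From a non-trivial $R$-representation of dimension $D$ we build a non-trivial $(R/D^B)$-representation of dimension at most $D^{1-c}$, where $B$ and $c$ depend only on $w$. Iterating leads to bounded dimension, where compactness yields a finite quotient of $G$.

We first isolate an almost irreducible piece of the representation. If it is small, we are done. Otherwise, the trace of a random element on this piece has bounded second moment, whereas the law forces a higher moment to be at least $D$ (Section~\ref{S:traces}). The central step converts this discrepancy into a vector in a tensor power. The vector is almost invariant under conjugation, and its orbit under left multiplication is non-trivial but is covered by only $\exp(D^{1-c})$ small balls (Section~\ref{S:orbits}).

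Such an orbit behaves like a small quotient of $G$. If the quotient has continuous directions, they span the new representation. If it is discrete, it cannot be finite, so it is an infinite group of slow growth as far as we can see. We then obtain the new representation from the derivative of a smooth map (Sections~\ref{S:gauss} and~\ref{S:local}).

\subsection{Dependence on the law}
Our exponent $\beta$ tends to zero as the length of $w$ grows. We do not obtain the conjectured value $1/2$, and we do not decide whether a group of intermediate growth can satisfy a law. The classification of finite simple groups enters through \cite{EMST} and through the following result.

\begin{thm}[Jones \cite{Jones}]\label{T:jones}
Only finitely many non-abelian finite simple groups satisfy a given non-trivial law.
\end{thm}

\section{Approximate representations}\label{S:approx}

\subsection{Conventions}
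We may assume that $w$ is cyclically reduced. We square it and replace each variable by a product of two new variables. The result is a consequence of $w$, and we call it $w$ again. It has even length $L\geq4$, and \emph{cyclically consecutive letters of $w$ involve distinct variables}.

Until the end of Section~\ref{S:descent} we fix a group $G$ as in Theorem~\ref{T:rep}, together with $F$ and $S$. We write $B(r)$ for the ball of radius $r$ in $F$. The operator norm is $\|\cdot\|$ and the Hilbert--Schmidt norm is $\|\cdot\|_2$. The Euclidean norm of a vector or tensor is $|\cdot|$. For operators we put $[X,Y]=XY-YX$. All vector spaces have finite dimension.

The real parameter $D$ is always assumed to exceed a threshold. This threshold, and the constants implicit in $O(\cdot)$, may depend on $G$, $S$, $w$ and the exponents appearing in the statement, but on nothing else.

\subsection{Essential representations}
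The group $G$ is perfect. For each $s\in S$ we fix a relation $u_s\in s[F,F]$, and we put $\kappa=\max_s|u_s|$.

\begin{lem}\label{L:perfect}
Let $z$ be a map from $F$ to a normed space such that $|z(su)-z(s)-z(u)|\leq\varepsilon$ for $s\in S$ and $|u|\leq\kappa$. Then $|z(s)|\leq|z(u_s)|+2\kappa\varepsilon$ for all $s\in S$.
\end{lem}

\begin{proof}
We have $|z(1)|\leq\varepsilon$, hence $|z(t)+z(t^{-1})|\leq2\varepsilon$ for $t\in S$. Up to $\kappa\varepsilon$, the vector $z(u_s)$ is the sum of the values of $z$ on the letters of $u_s$. Except for one occurrence of $s$, these letters can be grouped in inverse pairs.
\end{proof}

Let $\rho$ be an $R$-representation and $d=\max_s\|\rho(s)-1\|$. We call $\rho$ \emph{essential} if $d\geq1/(4\kappa^2)$. Lemma~\ref{L:perfect} with $z=\rho-1$ gives $d\leq\kappa/R+2\kappa^2d^2$. Therefore
\begin{equation}\label{E:gap}
\text{either $\rho$ is essential, or }\ \max_s\|\rho(s)-1\|\leq2\kappa/R.
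\end{equation}

\begin{lem}[Compression]\label{L:compress}
Let $\sigma$ be a unitary or orthogonal representation of $F$ and $\Pi$ an orthogonal projection. Assume that $\|[\sigma(s),\Pi]\|\leq\eta<1$ for $s\in S$, and that $\|(\sigma(u)-1)\Pi\|\leq\eta|u|$ for every relation $u$. Then there is a $1/(3\eta)$-representation $\rho$ on the range of $\Pi$ such that
\[
\|(\rho(u)-\sigma(u))\Pi\|\leq2\eta|u|\qquad(u\in F).
\]
If $\rho$ is not essential, then $(\sigma(s)-1)\Pi$ and $\Pi(\sigma(s)-1)$ have norm at most $8\kappa\eta$ for all $s\in S$.
\end{lem}

\begin{proof}
For $s$ in the basis of $F$, the singular values of $\Pi\sigma(s)\Pi$ on the range of $\Pi$ lie in $[1-\eta,1]$. Let $\rho(s)$ be its polar part, complexified in the real case. The displayed estimate holds for $s^{\pm1}$, hence for all $u$ by telescoping. The last assertion follows from \eqref{E:gap} and by taking adjoints.
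\end{proof}

Our projections come from the following form of the Davis--Kahan estimate \cite{DK}.

\begin{lem}[Spectral cut]\label{L:cut}
Let $\theta>0$ and let $A\geq0$ have at most $k$ eigenvalues in $[\theta/2,\infty)$. There is $t\in[\theta/2,\theta]$ such that $\Pi=1_{[t,\infty)}(A)$ satisfies $\|[U,\Pi]\|\leq2(k+1)\theta^{-1}\|[U,A]\|$ for every unitary $U$.
\end{lem}

We call $\Pi$ a \emph{cut of $A$ at level $\theta$}. Its rank is at most $k$.

\begin{proof}
Choose $t$ in an interval $(t_-,t_+)\subset[\theta/2,\theta]$ of length $\theta/(2k+2)$ without eigenvalues. For $Y=(1-\Pi)U\Pi$ we have $\|YA\|\geq t_+\|Y\|$ and $\|AY\|\leq t_-\|Y\|$, while $\|YA-AY\|\leq\|[U,A]\|$. The other off-diagonal block is handled in the same way.
\end{proof}

\subsection{Almost invariant measures}
Let $\rho$ be an $R$-representation of dimension $N\leq D$. For $g\in\U(N)$ put
\[
\ell(g)=\inf_{u\in F}\bigl(|u|/R+\|g-\rho(u)\|\bigr).
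\]
This function is symmetric and subadditive. We have $\ell(g)\leq\|g-1\|$, and $\ell(\rho(s))\leq1/R$ for $s\in S$. Since $G$ satisfies $w$,
\begin{equation}\label{E:law}
\|w(g_1,g_2,\dots)-1\|\leq L\max_i\ell(g_i).
\end{equation}

Let $\delta=D^{-a}$ with $a>0$, and let $\Lambda=D^{5/2}$. We denote by $\lambda_\delta$ and $\mu_\delta$ the probability measures on $\U(N)$ whose densities with respect to Haar measure are proportional to $e^{-\Lambda\ell/\delta}$ and $(e^{-\Lambda\ell/\delta}-e^{-\Lambda})_+$ respectively. Both are symmetric, and $\mu_\delta$ is supported on $\{\ell\leq\delta\}$.

\begin{lem}\label{L:measure}
We have $\mu_\delta\leq2\lambda_\delta$. A left or right translation by $h$ moves $\mu_\delta$ by at most $D^3\ell(h)/\delta$ in $L^1$-norm. It changes the logarithm of the density of $\lambda_\delta$ by at most the same amount.
\end{lem}

\begin{proof}
Let $f=(e^{-\Lambda\ell/\delta}-e^{-\Lambda})_+$. By a volume estimate, the set $\{\|g-1\|\leq\delta/2\}$ has Haar measure at least $(\delta/5)^{2N^2}\geq e^{-\Lambda/4}$. Hence $\int f\geq e^{-\Lambda}$, which gives the first claim. If $t=\Lambda\ell(h)/\delta\leq1$, a translation by $h$ changes $f$ pointwise by at most $2t(f+e^{-\Lambda})$. So it moves $\mu_\delta$ by at most $4t$, and this bound is trivial for $t>1$. The last claim is clear.
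\end{proof}

\section{Gaussian smoothing}\label{S:gauss}

\subsection{Two estimates}
Let $Z$ be a standard Gaussian vector in a Euclidean space $E$. Let $f$ be a measurable map of polynomial growth from $E$ to a Euclidean space.

\begin{lem}\label{L:hermite}
Let $0<t\leq\tau$. Put $\bar f(x)=\E f(x+\tau Z)$ and $f_t(x)=\E f(x+\sqrt{\tau^2-t^2}\,Z)$. If $\|f(x+\tau Z)-y\|_{L^2}\leq\varepsilon$ for some vector $y$, then
\[
|\nabla^k\bar f(x)|\leq\sqrt{k!}\,\tau^{-k}\varepsilon\quad(k\geq1),\qquad
\|f_t(x+tZ)-\bar f(x)\|_{L^2}\leq t\varepsilon/\tau.
\]
\end{lem}

\begin{proof}
Expand in Hermite polynomials. The variance of $f_t(x+tZ)$ equals $\sum_{k\geq1}t^{2k}|\nabla^k\bar f(x)|^2/k!$, and for $t=\tau$ it is at most $\varepsilon^2$.
\end{proof}

\begin{lem}\label{L:packing}
Let $A$ be a subset of a ball of radius $r$ in $E$. Let $h$ be a map on $A$ such that $\|f(x+tZ)-h(x)\|_{L^2}\leq\varepsilon$ for all $x\in A$. Then $h(A)$ is covered by at most $4\exp(r^2/t^2)$ balls of radius $3\varepsilon$.
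\end{lem}

\begin{proof}
The set $\{|f-h(x)|\leq\sqrt2\,\varepsilon\}$ has probability at least $1/2$ for the law of $x+tZ$. By Cauchy--Schwarz it has probability at least $\frac14\exp(-r^2/t^2)$ for the law of $x_0+tZ$, where $x_0$ is the centre of the ball. These sets are disjoint when $h(x)$ runs over a $3\varepsilon$-separated family.
\end{proof}

\subsection{Tangent representations}
The next statement turns a slowly moving vector into an essential representation. The function $\phi$ is an almost invariant potential whose gradient removes Gaussian noise.

\begin{prop}\label{P:tangent}
Let $\alpha\in(0,1/10)$, $a\geq1$ and $r\geq D^{a+6}$. Put $\tau=D^{-1/2+2\alpha}$ and $\eta=D^{-10}/r$. Let $F$ act orthogonally on a Euclidean space $E$, let $v\in E$, and let $\phi\colon E\to\mathbb R$ be Lipschitz. Assume the following for all $s\in S$ and all $x$ with $|x-v|\leq1$.
\begin{enumerate}
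\item $|sv-v|\leq D^a/r$, and $|uv-v|\geq1/4$ for some $u\in B(r)$.
\item $\|\nabla\phi(x+\tau Z)-v\|_{L^2}\leq10(|x-v|+D^{-\alpha})$.
\item $\|\phi(s(x+\tau Z))-\phi(x+\tau Z)\|_{L^2}\leq\eta$.
\item There is a subspace $E_0$, containing $v$ and the values of $\nabla\phi$, such that $\|(u-1)|_{E_0}\|\leq\eta|u|/(1+|v|)$ for every relation $u$.
\end{enumerate}
Then $G$ has an essential $(r/D^{a+5})$-representation of dimension at most $D^{1-\alpha}$.
\end{prop}

\begin{proof}
Let $\Psi(x)=\E\nabla\phi(x+\tau Z)$. Apply Lemma~\ref{L:hermite} to $\nabla\phi$ and to $\phi\circ s-\phi$. For $|x-v|\leq1/20$ we get
\begin{gather*}
\|\nabla\Psi(x)\|_2\leq1/\tau\leq\sqrt D,\qquad |\nabla^2\Psi(x)|\leq D,\\
|\Psi(sx)-s\Psi(x)|\leq D\eta,\qquad \|\nabla\Psi(sx)-s\nabla\Psi(x)s^{-1}\|\leq D\eta.
\end{gather*}

Let $v_j=\Psi^j(v)\in E_0$, $d_j=\max_s|sv_j-v_j|$ and $J=\lceil(a+1)/\alpha\rceil$. By (2), we have $|v_j-v|=O(D^{-\alpha})$ for $j\leq J$. So (1) gives $d_j\geq1/(5r)$ for these $j$, while $d_0\leq D^a/r$. Hence there is a first $j<J$ with $d_{j+1}\geq D^{-\alpha}d_j$. Put
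\[
d=d_j,\qquad A=\nabla\Psi(v_j),\qquad z(u)=uv_j-v_j.
\]
Then $d\leq d_0\leq D^{-6}$ and $\eta\leq5D^{-10}d$. The operator $A$ is symmetric, its range lies in $E_0$, and $\|[s,A]\|\leq2Dd$ for $s\in S$. By Taylor's formula,
\[
|sv_{j+1}-v_{j+1}-Az(s)|\leq Dd^2+D\eta.
\]
Thus $|Az(s_0)|\geq D^{-\alpha}d/2$ for some $s_0\in S$.

Let $\Pi$ be a cut of $A^2$ at level $D^{-2\alpha}/16$. Its rank is at most $32D^{2\alpha}\tau^{-2}\leq D^{1-\alpha}$, and $\|[s,\Pi]\|\leq\eta'$ with $\eta'=D^{a+4}/r\leq D^{-2}$. Since $|A(1-\Pi)z(s_0)|\leq D^{-\alpha}d/4$, we have $|\Pi z(s_0)|\geq d/D$.

Lemma~\ref{L:compress} provides an $(r/D^{a+5})$-representation on the range of $\Pi$. Suppose that it is not essential. For $|u|\leq\kappa$ we then have
\[
|\Pi z(su)-\Pi z(s)-\Pi z(u)|=|\Pi(s-1)z(u)|\leq8\kappa^2\eta'd.
\]
Moreover $|z(u_s)|\leq\kappa\eta$ by (4). Lemma~\ref{L:perfect} yields $|\Pi z(s_0)|=O(d/D^2)$, a contradiction.
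\end{proof}

\section{Local quotients}\label{S:local}

\subsection{From local quotients to representations}

\begin{df}
A \emph{local quotient of radius $R$} of $G$ is an equivalence relation $\sim$ on $B(R)$, with at least two classes, such that
\begin{itemize}
\item elements with the same image in $G$ are equivalent;
\item $u_1\sim u_1'$ and $u_2\sim u_2'$ imply $u_1u_2\sim u_1'u_2'$, if both products lie in $B(R)$.
\end{itemize}
Its \emph{size} is the number of classes.
\end{df}

\begin{prop}\label{P:local}
Let $\alpha\in(0,1/10)$ and $R\geq D^{18}$. If $G$ has a local quotient of radius $R$ and size at most $\exp(D^{1-8\alpha})$, then it has an essential $(R/D^{17})$-representation of dimension at most $D^{1-\alpha}$.
\end{prop}

\begin{proof}
Let $Q$ be the set of classes, and let $|q|$ be the least length of an element of $q$. The values of $|q|$ form an interval of integers.

We first show that some class has $|q|>R/(10L)$. Otherwise, multiplying short representatives makes $Q$ a non-trivial finite group, and $B(R)\to Q$ extends to an epimorphism $F\to Q$. The group $Q$ satisfies $w$ and all relations of length at most $R$. In particular it is perfect, so it maps onto one of the finitely many simple groups of Theorem~\ref{T:jones}. There are finitely many epimorphisms from $F$ onto these groups, and none factors through $G$. So none kills all relations of length at most $R$, once $D$ is large. This is a contradiction.

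For $s$ in the basis of $F$, the rule $[u]\mapsto[su]$, where $u,su\in B(R)$, is a partial bijection of $Q$. Extend it to a permutation. We obtain an action of $F$ on $Q$ with $u[u']=[uu']$ whenever $|u|+|u'|\leq R$, and hence an action on $E=\ell^2(Q,\mathbb R)$.

Put $H=D^{1-8\alpha}$ and $r=R/D^{11}$. We check the hypotheses of Proposition~\ref{P:tangent} with $a=1$. Note that $\eta=D/R$ and $\tau\sqrt H=D^{-2\alpha}$. Let $v=f/|f|$, where
\[
f(q)=\bigl(e^{-3H|q|/r}-e^{-H}\bigr)_+.
\]
We have $|f(sq)-f(q)|\leq(6H/r)(f(q)+e^{-H})$. As $|Q|\leq e^H$, it follows that $|sv-v|\leq12H/r\leq D/r$. If $|u|=|[u]|=\lfloor r\rfloor$, then $v$ and $uv$ have disjoint supports. This proves (1).

For $u\in B(R/2)$ the vector $uv$ depends only on $q=[u]$. We denote it by $qv$. Put
\[
\phi(y)=\max\Bigl\{0,\ \max_{|q|<R/4}\bigl(1-4|q|/R\bigr)\langle qv,y\rangle\Bigr\},
\qquad W=\max_{|q|\leq R/2}|\langle qv,Z\rangle|.
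\]
Since $|Q|\leq e^H$, we have $\|W\|_{L^2}\leq3\sqrt H$. Let $y=x+\tau Z$ and $\xi=\nabla\phi(y)$. Almost surely $|\xi|\leq1$ and $\langle\xi,y\rangle\geq\langle v,y\rangle$, so $\langle v-\xi,x\rangle\leq2\tau W$. Therefore
\[
|v-\xi|^2\leq2\langle v-\xi,v\rangle\leq4\tau W+2|x-v|\,|v-\xi|.
\]
Hence $|v-\xi|\leq2|x-v|+2\sqrt{\tau W}$, which gives (2). Next, $|\phi(sy)-\phi(y)|\leq4(|x|+\tau W)/R$, which gives (3).

For (4), let $E_0$ consist of the functions supported on $\{|q|\leq R/2\}$. Relations of length at most $R/2$ act trivially on $E_0$. For longer relations the required bound exceeds $2$.
\end{proof}

\subsection{Representations with a small image}
We now treat representations of large dimension whose image has few points at a fine scale. As in the classical arguments of Jordan and Zassenhaus, we study the elements close to the identity.

\begin{prop}\label{P:image}
Let $\alpha\in(0,1/10)$, $n=D^a$ with $a\geq1$, and $R\geq n^{23}$. Let $\rho$ be an essential $(n^{100}R)$-representation of dimension at most $n$. Assume that $\rho(B(R))$ is covered by $\exp(D^{1-8\alpha})$ sets of diameter at most $n^{-100}$ in operator norm. Then $G$ has an essential $(R/n^{21})$-representation of dimension at most $D^{1-\alpha}$.
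\end{prop}

\begin{proof}
Let $H=D^{1-8\alpha}$ and $\Delta(u)=\max_s\|[\rho(s),\rho(u)]\|$. The function $\Delta$ is symmetric and subadditive. Consider the statement
\begin{equation}\label{E:central}
|u|\leq R/D^2\ \text{ and }\ \|\rho(u)-1\|\leq n^{-20}\quad\Longrightarrow\quad\Delta(u)\leq\frac{\|\rho(u)-1\|}{n}+n^{-50}.
\end{equation}

\textbf{Case 1: \eqref{E:central} fails for some $u$.}
Write $\rho(u)=1+t\xi$ with $\|\xi\|=1$. Then $n^{-50}/2\leq t\leq n^{-20}$. Put $\xi^h=\rho(h)\xi\rho(h)^{-1}$. For some $s_0\in S$ we have $\|\xi^{s_0}-\xi\|\geq1/n$.

Let $k=\lceil2H\rceil$. Suppose that there are $h_1,\dots,h_k\in B(R/D^2)$ such that each $\xi^{h_i}$ is at Hilbert--Schmidt distance at least $n^{-10}$ from the span of the previous ones. For $I\subset\{1,\dots,k\}$ the ordered product $\prod_{i\in I}(1+t\xi^{h_i})$ lies in $\rho(B(R))$. It is within $k^2t^2$ of $1+t\sum_{i\in I}\xi^{h_i}$. So these $2^k>e^H$ products are $tn^{-11}$-separated, contrary to our assumption. Hence there is a subspace $W$, of dimension less than $k$, within distance $n^{-10}$ of every $\xi^h$ with $h\in B(R/D^2)$.

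Let $\zeta=(\xi^{s_0}-\xi)/\|\xi^{s_0}-\xi\|_2$. View $\rho$ as an $R$-representation, and let $\mu=\mu_\delta$ with $\delta=n^{-12}$ and with $n$ in the role of $D$. For $g$ in the support of $\mu*\mu$, the unit vector $g\zeta g^{-1}$ is within $3n^{-9}$ of $W$. Let $P_g$ be the projection on the line that it spans in the space of matrices, and let $\Omega=\E_{\mu*\mu}P_g$. Then $\Omega$ has fewer than $k$ eigenvalues above $n^{-4}$. Moreover
\[
\|[\Ad\rho(s),\Omega]\|\leq n^{15}/R,\qquad
\langle\Omega\zeta,\zeta\rangle=\|\E_\mu P_g\|_2^2\geq n^{-2}.
\]
A cut $\Pi$ of $\Omega$ at level $n^{-3}$ therefore satisfies $\|[\Ad\rho(s),\Pi]\|\leq n^{20}/R$ and $\|\Pi\zeta\|_2\geq1/(2n)$. Compress $\Ad\rho$ by Lemma~\ref{L:compress}. If the result were not essential, the definition of $\zeta$ would give $\|\Pi\zeta\|_2\leq8\kappa n^{43/2}/R<1/(2n)$. So it is the required representation.

\textbf{Case 2: \eqref{E:central} holds.}
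We adapt Gr\"un's lemma on the centre of a perfect group. Let $|u|\leq R/D^3$ and $\Delta(u)\leq n^{-21}$. Put $z(h)=\rho(huh^{-1}u^{-1})-1$. Then $\|z(h)\|\leq|h|\Delta(u)$ and
\[
1+z(sh)=\rho(s)(1+z(h))\rho(s)^{-1}(1+z(s)).
\]
For $|h|\leq\kappa$ we apply \eqref{E:central} to $huh^{-1}u^{-1}$ and get
\[
\|z(sh)-z(s)-z(h)\|=O\bigl(\Delta(u)/n+n^{-50}\bigr).
\]
Also $\|z(u_s)\|\leq n^{-100}$ and $\Delta(u)=\max_s\|z(s)\|$. Lemma~\ref{L:perfect} gives $\Delta(u)\leq n^{-49}$. Thus $\Delta$ takes no value in $(n^{-49},n^{-21}]$ on $B(R/D^3)$.

Let $\mathcal N=\{u\in B(R/D^3)\mid\Delta(u)\leq n^{-21}\}$. We have $\Delta(sus^{-1})\leq3\Delta(u)$ for $s\in S$. Because of the gap, $\mathcal N$ is closed under inversion, products and conjugation by generators, as long as one stays in $B(R/D^3)$. It contains the relations in this ball. Hence the condition $u^{-1}u'\in\mathcal N$ defines an equivalence relation on $B(R/D^4)$ with both listed properties of a local quotient. It has at most $e^H$ classes.

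If there were only one class, the matrices $\rho(s)$ would commute up to $n^{-21}$. Then $\|\rho(s)-\rho(u_s)\|=O(n^{-21})$, and $\rho$ would not be essential. So we have a local quotient, and Proposition~\ref{P:local} applies.
\end{proof}

\section{Laws and large traces}\label{S:traces}

In this section and the next, $\rho$ is an essential $R$-representation of dimension $N\leq D$. We write $x\lesssim y$ if $x\leq D^ay$ for an exponent $a$ that \emph{depends only on $w$}. We assume that $R\geq D^B$, where $B$ is chosen after all these exponents and depends only on $w$.

Given a random matrix $x$, an independent copy $x'$ and an even integer $q$, put
\[
[x]_q=\bigl(\E|\tr(x^*x')|^q\bigr)^{1/2q}=\bigl\|\E(x\otimes\bar x)^{\otimes q/2}\bigr\|_2^{1/q}.
\]

\begin{lem}\label{L:seminorm}
We have $[x^*]_q=[x]_q$ and $[x+y]_q\leq[x]_q+[y]_q$. If $(a,b)$ is a pair of random contractions independent of $x$, then $[axb]_q\leq[x]_q$.
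\end{lem}

\begin{proof}
The first and last claims follow from the tensor formula. If $y'$ is a copy of $y$ independent of $x$, then Cauchy--Schwarz applied to the two tensors gives $\|\tr(x^*y')\|_{L^q}\leq[x]_q[y]_q$. Now expand $\tr((x+y)^*(x'+y'))$ and use Minkowski's inequality.
\end{proof}

For an orthogonal projection $T$ of $\mathbb C^N$ we write $\chi_\delta=\tr(Tg^{-1}g')$, where $g$ and $g'$ are independent with law $\mu_\delta$.

\subsection{An almost irreducible piece}
The next proposition replaces Schur orthogonality. Its proof uses the purification martingale of repeated quantum measurements, see \cite{MK}.

\begin{prop}\label{P:irreducible}
Let $\delta_*=D^{-a}$, where $a$ depends only on $w$. There is an orthogonal projection $T$ such that
\begin{enumerate}
\item $\|[g,T]\|\lesssim\ell(g)$ for all $g\in\U(N)$;
\item $\|(\rho(s)-1)T\|\geq D^{-2}$ for some $s\in S$;
\item $\E|\chi_\delta|^2\leq3$ whenever $\delta\geq D^6\delta_*$.
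\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal E(Y)=\int gYg^{-1}d\mu_{\delta_*}(g)$ and $\mathcal A=\{\mathcal E(Y)\mid Y=Y^*,\ \|Y\|\leq1/2\}$. By Lemma~\ref{L:measure}, every $A\in\mathcal A$ satisfies $\|[\rho(s),A]\|\leq\eta$, where $\eta=D^3/(\delta_*R)$. For a matrix $X$ with $\|X\|_2=1$, put
\[
\langle A\rangle=\tr(X^*AX),\qquad d(X)=\max_{A\in\mathcal A}\|X^*(A-\langle A\rangle)X\|_2.
\]

We define a Markov chain starting from $X_0=N^{-1/2}\cdot1$. Given $X_j=X$, choose $A$ realising $d(X)$, and put $B_\pm=\sqrt{(1\pm A)/2}$ and $p_\pm=(1\pm\langle A\rangle)/2$. With probability $p_\pm$, let $X_{j+1}=B_\pm X/\sqrt{p_\pm}$.

The matrices $X_j^*X_j$ have trace one. They form a martingale with increments $\pm X^*(A-\langle A\rangle)X/(2p_\pm)$. Since $\|X_j^*X_j\|_2\leq1$, we get $\sum_j\E\,d(X_j)^2\leq1$. Fix $j\leq D^{20}$ with $\E\,d(X_j)^2\leq D^{-20}$.

The power series of the square root gives $\|[\rho(s),B_\pm]\|\leq\eta/2$. As $B_+^2+B_-^2=1$,
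\[
\sum_\pm\|[\rho(s),B_\pm X]\|_2^2\leq\bigl(\|[\rho(s),X]\|_2+\eta\bigr)^2.
\]
By induction, $\E\|[\rho(s),X_j]\|_2^2\leq(j\eta)^2$.

Choose $s_0$ with $\|\rho(s_0)-1\|\geq1/(4\kappa^2)$. The variable $\|X_j(\rho(s_0)-1)\|_2^2$ is at most $4$. By the martingale property its mean is at least $1/(16\kappa^4D)$. So it exceeds $D^{-2}$ with probability at least $1/(100\kappa^4D)$. By Markov's inequality, some value $X$ of $X_j$ satisfies
\[
d(X)\leq D^{-9},\qquad\max_s\|[\rho(s),X]\|_2\leq D^{21}\eta,\qquad\|X(\rho(s_0)-1)\|_2\geq D^{-1}.
\]

Let $T$ be a cut of $XX^*$ at level $D^{-5}$. Then $\|[\rho(s),T]\|\lesssim1/R$, which implies (1). We have $\|(1-T)X\|_2\leq D^{-2}$ and $\|(\rho(s_0)-1)X\|_2\geq1/(2D)$, which imply (2).

Finally, $\|T(A-\langle A\rangle)T\|_2\leq2D^5d(X)\leq2D^{-4}$ for every $A\in\mathcal A$. The number $\E|\chi_{\delta_*}|^2$ is the trace of the map $Y\mapsto T\mathcal E^2(Y)T$ on the space of matrices with $Y=TYT$. Compute it in a Hermitian orthonormal basis that contains $T/\|T\|_2$. This vector contributes at most $1$, and each other vector at most $4D^{-4}$. So $\E|\chi_{\delta_*}|^2\leq2$. By Lemma~\ref{L:seminorm}, the same bound holds for the measure $\mu_\delta*\mu_{\delta_*}$. This measure is within $D^{-3}$ of $\mu_\delta$ in $L^1$-norm, and $|\chi_\delta|^2\leq D^2$. This proves (3).
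\end{proof}

\subsection{The effect of the law}
We will need the measures $\mu_\delta$ at scales where they no longer preserve $T$. We therefore apply the law on the larger space that $T$ sweeps out along a random product. This space is a linear analogue of the inverted orbits of \cite{BE}.

\begin{prop}\label{P:heavy}
There is $c_1>0$, depending only on $L$, with the following property. If $T$ has rank at least $D^{1-c_1}$ and $\delta=D^{-a}$ with $a\geq3$, then $\E|\chi_\delta|^L\geq D$.
\end{prop}

\begin{proof}
Let $\varepsilon\in(0,1)$ be small in terms of $L$, and put $c_1=\varepsilon/(5L)$. Let $g_1,g_2,\dots$ be independent with law $\mu_\delta*\mu_\delta$, and let $P=1-T$. The maps
\[
\mathcal E(Y)=\E\,g_1Yg_1^{-1},\qquad\mathcal L(Y)=P\mathcal E(PYP)P
\]
are positive semi-definite contractions of the Hilbert space of matrices. Put
\[
U=g_k\cdots g_1,\qquad U'=Pg_kP\cdots Pg_1P,\qquad Q=\E\,U'^*U'=\mathcal L^k(1).
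\]
Then $0\leq Q\leq P$. So $d_k=\tr(1-Q)=\langle(1-\mathcal L^k)1,1\rangle$ lies in $[D^{1-c_1},D]$. Hence some power of two $k\leq D^{c_1/\varepsilon}$ satisfies $d_{2k}\leq(1+\varepsilon)d_k$. We fix it, and put $d=d_k$ and $A=1-Q$. Then $\|A\|_2^2\leq\tr A=d$, and
\begin{equation}\label{E:killed}
\tr(A-A^2)=d_{2k}-d_k\leq\varepsilon d,\qquad\E\|U'A\|_2^2=\tr(QA^2)\leq\varepsilon d.
\end{equation}
We have $Q=PQP$, and $k(1-t)t^k\leq1-t^k$ on $[0,1]$. Therefore
\begin{equation}\label{E:window}
\begin{split}
\E\|[U,A]\|_2^2&=2\langle(1-\mathcal E^k)Q,Q\rangle\leq2k\langle(1-\mathcal E)Q,Q\rangle\\
&=2k\langle(1-\mathcal L)\mathcal L^{2k}1,1\rangle\leq2(d_{2k}-d_k)\leq2\varepsilon d.
\end{split}
\end{equation}

Let $x=(U-U')A$, so that $\|x\|\leq2$. For each variable $y$ of $w$ take an independent copy $(U_y,x_y)$ of $(U,x)$. Let $W$ be the matrix obtained from $w$ by substituting $x_y$ for $y$ and $x_y^*$ for $y^{-1}$. In this product, replace each $x_y$ by $U_yA$, and then move all factors $A$ to the right. By \eqref{E:killed} and \eqref{E:window},
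\[
\E\bigl\|W-w((U_y)_y)A^L\bigr\|_2\leq C\sqrt{\varepsilon d},
\]
where $C$ depends only on $L$. By \eqref{E:law}, $\|w((U_y)_y)-1\|\leq2Lk\delta$. Moreover $\tr A^{L+1}\geq d-L\tr(A-A^2)$. For $\varepsilon$ small enough we obtain
\[
|\E\tr(WA)|\geq\bigl(1-L\varepsilon-C\sqrt\varepsilon-2Lk\delta\bigr)d\geq d/2.
\]

The left side is a complete contraction of tensors of the form $\E(x^{\otimes i}\otimes\bar x^{\otimes j})$, one for each variable, with $A$ absorbed into one of them. Cyclically consecutive letters involve distinct variables, so no tensor is contracted with itself. By repeated use of Cauchy--Schwarz, the contraction is at most the product of the Hilbert--Schmidt norms. Each norm is at most $[x]_L^{i+j}$. Hence $[x]_L^L\geq d/2$.

On the other hand,
\[
U-U'=\sum_{i=0}^kg_k\cdots g_{i+1}\,T\,(g_iP)\cdots(g_1P).
\]
Every term contains a factor $g_{i+1}T$ or $Tg_k$ that is independent of the other factors. By Lemma~\ref{L:seminorm}, $[x]_L\leq(k+1)[gT]_L$, where $g$ has law $\mu_\delta$. Consequently
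\[
\E|\chi_\delta|^L=[gT]_L^{2L}\geq\frac{d^2}{4(k+1)^{2L}}\geq D.\qedhere
\]
\end{proof}

\section{Small orbits}\label{S:orbits}

We keep the setting of Section~\ref{S:traces}. Put
\[
\gamma=\frac1{24L},\qquad p=4L+2.
\]
Let $\mathcal M$ be the space of complex $N\times N$ matrices, viewed as a real Euclidean space with inner product $\operatorname{Re}\tr(x^*y)$. The group $\U(N)$ acts orthogonally on each real tensor power $\mathcal M^{\otimes j}$ by left and by right multiplication. These actions commute. We write them $gv$ and $vg$.

\subsection{Construction of a small orbit}
We look for a polynomial function of a matrix that can be computed from very noisy copies of that matrix. Such a function has few distinguishable values. The link between polynomial estimation and cumulants is borrowed from Schramm and Wein \cite{SW}.

\begin{prop}\label{P:orbit}
One of the following holds.
\begin{enumerate}
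\item $G$ has an essential $R'$-representation of dimension at most $D^{1-c_1}$, with $R\lesssim R'$.
\item There are $j\leq p$, a vector $v\in\mathcal M^{\otimes j}$ with $|v|\leq D^p$, and $\delta\in(0,1)$ with $1/\delta\lesssim1$, such that
\begin{enumerate}
\item $|gvg^{-1}-v|\lesssim\ell(g)$ for all $g\in\U(N)$;
\item $\{gv\mid\ell(g)\leq\delta\}$ is covered by $\exp(D^{1-\gamma})$ balls of radius $D^{-\gamma}$;
\item $|\rho(u)v-v|\geq1/2$ for some $u\in F$ with $|u|\leq D^{-3p}\delta R$.
\end{enumerate}
\end{enumerate}
\end{prop}

\begin{proof}
Let $\delta_k=D^{-10pk}$ and $k_*=2+p^2/\gamma$. Apply Proposition~\ref{P:irreducible} with $\delta_*=\delta_{k_*}$. If $T$ has rank at most $D^{1-c_1}$, then Lemma~\ref{L:compress} gives (1). Otherwise, for $1\leq k<k_*$, the variable $\xi_k=\operatorname{Re}\chi_{\delta_k}$ satisfies
\begin{equation}\label{E:moments}
\E|\xi_k|\leq2,\qquad\E\,\xi_k^L\geq2^{-L}D.
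\end{equation}
The second bound follows from Proposition~\ref{P:heavy}, because every mixed moment $\E\,\chi_\delta^i\bar\chi_\delta^j$ is a squared norm.

\textbf{Choice of scales.}
For a probability measure $\mu$ on $\U(N)$, let $M_j(\mu)=\int(gT)^{\otimes j}d\mu(g)$. Then $|M_j(\mu_{\delta_k})|^2=\E\,\xi_k^j$. In particular $1\leq|M_p(\mu_{\delta_k})|\leq D^{p/2}$ for $1\leq k<k_*$. So there is $k\geq1$ with $k+p<k_*$ such that $\mu=\mu_{\delta_k}$ and $\nu=\mu_{\delta_{k+p}}$ satisfy $|M_p(\mu)|\geq D^{-\gamma}|M_p(\nu)|$. We write $\varepsilon_i=\delta_{k+i}$ for $0\leq i\leq p$.

Put $b=D^{3\gamma}$ and define $\theta$ by $|M_p(\nu)|=\theta^{p-1}$. By \eqref{E:moments} and H\"older's inequality,
\[
\theta\geq D^{1/(4L)}=b^2,\qquad|M_j(\nu)|\leq2\theta^{j-1}\quad(1\leq j\leq p).
\]
Let $K_j\in\mathcal M^{\otimes j}$ be the $j$-th cumulant tensor of $gT$, where $g$ has law $\nu$. It is a universal linear combination of products of moment tensors, indexed by the partitions of $\{1,\dots,j\}$. The trivial partition contributes $M_j(\nu)$. A partition with $m$ blocks contributes a tensor of norm $O(\theta^{j-m})$. Thus
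\begin{equation}\label{E:cumulants}
|K_j|=O(\theta^{j-1}),\qquad|K_p-M_p(\nu)|=O(\theta^{p-2}).
\end{equation}

Let $C_0=M_p(\mu*\mu)/|M_p(\mu)|$. Then $|C_0|\leq1$ and $\langle C_0,T^{\otimes p}\rangle=|M_p(\mu)|$. By Lemma~\ref{L:measure}, elements in the support of $\nu$ move $C_0$ by at most $D^3\varepsilon_p/\varepsilon_0$. Hence $\langle C_0,M_p(\nu)\rangle\geq|M_p(\mu)|/2$. With \eqref{E:cumulants} we get
\begin{equation}\label{E:signal}
\langle C_0,K_p\rangle\geq\tfrac14D^{-\gamma}\theta^{p-1}.
\end{equation}

\textbf{A sequence of polynomials.}
We write $C[\,\cdot\,]$ for the contraction of a symmetric tensor $C$ with a tensor of lower order. For $1\leq i<p$ we define symmetric tensors in $\mathcal M^{\otimes(p-i)}$ recursively by
\[
v_i=\sum_{j<i}\binom ijC_j\bigl[T^{\otimes(i-j)}\bigr],\qquad C_i=-\int gv_i\,d\mu_{\varepsilon_i}(g).
\]
By induction $|C_i|\leq|v_i|\leq D^i$. Lemma~\ref{L:measure} gives
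\begin{equation}\label{E:left}
|gC_i-C_i|\leq D^{p+3}\ell(g)/\varepsilon_i\qquad(0\leq i<p).
\end{equation}
Conjugation by $g$ moves $T$ and all our measures by an amount $\lesssim\ell(g)$. By induction the same holds for every $C_i$ and $v_i$.

For $0\leq i<p$ and $x\in\mathcal M$, put
\[
P_i(x)=\sum_{j\leq i}\binom ijC_j\bigl[x^{\otimes(i-j)}\bigr].
\]
Thus $P_0=C_0$, and $P_i(T)=v_i+C_i$ for $i\geq1$. The binomial formula gives
\begin{equation}\label{E:appell}
P_i(x+z)=\sum_{j\leq i}\binom ijP_j(x)\bigl[z^{\otimes(i-j)}\bigr].
\end{equation}
Let $i\in\{1,\dots,p\}$ be maximal such that $|P_j(T)|\leq b^j$ for all $j<i$. Put $\delta=D^{-3p}\varepsilon_{i-1}$. By \eqref{E:left}, if $\ell(g)\leq\delta$ and $j<i$, then $|P_j(gT)-gP_j(T)|\leq1$. Hence
\begin{equation}\label{E:lower}
|P_j(gT)|\leq2b^j\qquad(j<i,\ \ell(g)\leq\delta).
\end{equation}

We claim that $i<p$. Suppose that $i=p$, and let $x=gT$ with $g$ of law $\nu$. Then \eqref{E:lower} applies to $x$. For every polynomial map $f\colon\mathcal M\to\mathcal M$ we have the cumulant expansion
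\[
\E\langle f(x),x\rangle=\sum_{m\geq0}\frac1{m!}\bigl\langle\E\nabla^mf(x),K_{m+1}\bigr\rangle.
\]
It follows by comparing coefficients in the identity $\nabla\Phi=\Phi\nabla\log\Phi$, where $\Phi(t)=\E e^{\langle t,x\rangle}$. For $f=P_{p-1}$, formula \eqref{E:appell} turns it into
\[
\E\langle P_{p-1}(x),x\rangle=\sum_{j=0}^{p-1}\binom{p-1}j\bigl\langle\E P_j(x),K_{p-j}\bigr\rangle.
\]
The term $j=0$ is $\langle C_0,K_p\rangle$. The other terms are $O(b\theta^{p-2})$ by \eqref{E:cumulants} and \eqref{E:lower}. The left side is at most $2\sqrt D\,b^{p-1}\leq2b\theta^{p-2}$, because $b^{p-2}=\sqrt D$ and $\theta\geq b^2$. Hence $\langle C_0,K_p\rangle=O(\theta^{p-1}/b)$. This contradicts \eqref{E:signal} and proves the claim.

\textbf{The orbit.}
Let $v=v_i/b^i$. We have already proved (a). By maximality of $i$, we have $|v_i+C_i|>b^i$. So $|gv-v|>1$ for some $g$ with $\ell(g)\leq\varepsilon_i$. Choose $u$ with $|u|\leq2\varepsilon_iR$ and $\|g-\rho(u)\|\leq2\varepsilon_i$. Since $\varepsilon_i=D^{-7p}\delta$, this element satisfies (c).

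For (b), define a map on $\mathcal M^i$ by
\[
f(y_1,\dots,y_i)=\sum_{I\subset\{1,\dots,i\}}C_{i-|I|}[y_I],\qquad y_I=\bigotimes_{m\in I}y_m.
\]
As in \eqref{E:appell}, we have $f(x+z_1,\dots,x+z_i)=\sum_IP_{i-|I|}(x)[z_I]$. Take $x=gT$ with $\ell(g)\leq\delta$, and $z_m=\sqrt b\,Z_m$ with independent standard Gaussian vectors $Z_m$. The terms of the sum are orthogonal in $L^2$. So \eqref{E:lower} gives
\[
\E|f(x+z_1,\dots,x+z_i)-P_i(x)|^2=\sum_{I\neq\emptyset}b^{|I|}|P_{i-|I|}(x)|^2\leq2^{p+2}b^{2i-1}.
\]
The points $(x,\dots,x)$ have norm at most $\sqrt{pD}$. By Lemma~\ref{L:packing}, the values $P_i(gT)$ are covered by $4\exp(pD/b)$ balls of radius $O(b^{i-1/2})$. Finally, \eqref{E:left} for the indices below $i$ gives $|P_i(gT)-C_i-gv_i|\leq1$. Dividing by $b^i$ yields (b).
\end{proof}

\subsection{Refining the orbit}
The covering in (b) is too coarse for Proposition~\ref{P:image}. We improve it by iterating a smooth map that contracts all but a few directions. The same mechanism bounds the dimension of attractors \cite{MP}.

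\begin{prop}\label{P:refine}
In case (2) of Proposition~\ref{P:orbit}, the group $G$ has an essential $R'$-representation of dimension at most $D^{1-\gamma/80}$, with $R\lesssim R'$.
\end{prop}

\begin{proof}
Let $E$ be the tensor power that contains $v$, and let $\sigma$ be the left action of $F$ on $E$ through $\rho$. For every relation $u$ we have $\|\sigma(u)-1\|\leq p|u|/R$. Put
\[
n=D^{3p}\geq\dim E,\qquad\alpha=\gamma/10,\qquad\tau=D^{-1/2+2\alpha},\qquad H=D^{1-\gamma}.
\]

\textbf{A potential.}
Let $m=\lambda_\delta*\lambda_\delta$ and
\[
\phi(y)=2\tau^2\log\int\exp\Bigl(\frac{\langle gv,y\rangle}{2\tau^2}\Bigr)dm(g).
\]
Then $|\nabla\phi|\leq|v|$. By Lemma~\ref{L:measure} and (a),
\begin{equation}\label{E:phi}
|\phi(hy)-\phi(y)|\leq D^3\ell(h)/\delta,\qquad|\phi(hyh^{-1})-\phi(y)|\lesssim(1+|y|)\ell(h).
\end{equation}
We claim that, for all $x\in E$ and $\ell(h)\leq\delta/D^3$,
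\begin{equation}\label{E:oracle}
\|\nabla\phi(x+\tau Z)-hv\|_{L^2}\leq3|x-hv|+2D^{-2\alpha}.
\end{equation}
This is a form of the oracle inequality for exponential weights \cite{LB}. We include the proof.

We have $\lambda_\delta\{\ell\leq\delta\}\geq1/2$. By (b) and Cauchy--Schwarz, the set of $g$ with $|gv-v|\leq2D^{-\gamma}$ has $m$-measure at least $e^{-H}/4$. Put $a_g=gv-x$ and $\varepsilon=|x-hv|+2D^{-\gamma}$. Translating by $h$, we get $m\{|a_g|\leq\varepsilon\}\geq e^{-2H}$.

As $|gv|$ is constant, $\nabla\phi(x+\tau Z)-x$ is the mean of $a_g$ for the probability measure
\[
dm'(g)=\mathcal Z^{-1}\exp\Bigl(\frac{\langle a_g,Z\rangle}{2\tau}-\frac{|a_g|^2}{4\tau^2}\Bigr)dm(g),
\]
where $\mathcal Z$ is the normalising factor. Jensen's inequality gives
\[
\frac1{8\tau^2}\int|a_g|^2dm'\leq\log\int\exp\Bigl(\frac{\langle a_g,Z\rangle}{2\tau}-\frac{|a_g|^2}{8\tau^2}\Bigr)dm-\log\mathcal Z.
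\]
The integral on the right has expectation $1$. Restricting $\mathcal Z$ to $\{|a_g|\leq\varepsilon\}$ and using Jensen's inequality again, we find $\E\log\mathcal Z\geq-2H-\varepsilon^2/(4\tau^2)$. Hence $\E\int|a_g|^2dm'\leq2\varepsilon^2+16D^{-6\alpha}$, and \eqref{E:oracle} follows.

\textbf{Iteration.}
Let $\Psi(x)=\E\nabla\phi(x+\tau Z)$. Fix the least integer $J$ with $D^{-J\alpha}\leq n^{-102}$, and note that it depends only on $L$. For $j\leq J$ put
\[
\mathcal O_j=\{\Psi^j(hv)\mid\ell(h)\leq\delta/D^3\}.
\]
By \eqref{E:oracle}, we have $|\Psi^j(hv)-hv|=O(D^{-2\alpha})$. In particular the left side of \eqref{E:oracle} is at most $1$ at $x=\Psi^j(hv)$.

Apply Lemma~\ref{L:hermite} to $f=\nabla\phi$ with $t=\tau D^{-(j+1)\alpha}/3$, and then Lemma~\ref{L:packing} to $f_t$. We find that $\Psi$ maps the intersection of $\mathcal O_j$ with a ball of radius $D^{-j\alpha}$ into a union of $4\exp(9D^{1-2\alpha})$ balls of radius $D^{-(j+1)\alpha}$. Starting from (b), we conclude that $\mathcal O_J$ is covered by $\exp(D^{1-\alpha})$ balls of radius $n^{-102}$.

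Let $v'=\Psi^J(v)$. The map $\Psi$ is $(|v|/\tau)$-Lipschitz and takes values of norm at most $|v|$. So \eqref{E:phi}, (a) and Lemma~\ref{L:hermite} give
\begin{equation}\label{E:vprime}
|\Psi^J(hv)-hv'|\lesssim\ell(h),\qquad|hv'h^{-1}-v'|\lesssim\ell(h).
\end{equation}

\textbf{Compression.}
Consider the positive operator $\Omega=\int_{\U(N)}(v'g)\otimes(v'g)\,dg$ on $E$, where $dg$ is Haar measure. By \eqref{E:vprime}, we have $\|[\sigma(s),\Omega]\|\lesssim1/R$. Moreover
\[
\|(\sigma(u)-\sigma(u'))\Omega^{1/2}\|_2=|\sigma(u)v'-\sigma(u')v'|.
\]
Let $\Pi$ be a cut of $\Omega$ at level $1/(Dn)$. It commutes with the right action, so $|(1-\Pi)v'|^2=\tr((1-\Pi)\Omega)\leq1/D$. Also
\begin{equation}\label{E:flat}
\|(\sigma(u)-\sigma(u'))\Pi\|\leq n\,|\sigma(u)v'-\sigma(u')v'|.
\end{equation}
Let $\rho'$ be the compression of $\sigma$ to the range of $\Pi$, given by Lemma~\ref{L:compress} with $\eta\lesssim1/R$.

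Suppose that $\rho'$ is essential. By \eqref{E:vprime}, \eqref{E:flat} and the covering of $\mathcal O_J$, there is $R_1$ with $R\lesssim R_1$ such that $\rho'$ is an $(n^{100}R_1)$-representation and $\rho'(B(R_1))$ is covered by $\exp(D^{1-\alpha})$ sets of diameter at most $n^{-100}$. We conclude by Proposition~\ref{P:image}, with $\alpha/8$ in place of $\alpha$.

Suppose that $\rho'$ is not essential. Then $\bar v=\Pi v'$ satisfies $|\sigma(s)\bar v-\bar v|\lesssim1/R$ and $|\bar v-v|\leq D^{-\alpha}$. We apply Proposition~\ref{P:tangent} to $\bar v$ and $\phi$, with $r=D^{-3p}\delta R$ and $E_0=E$. Hypothesis (1) follows from (c), with an exponent $a$ that depends only on $w$. Hypothesis (2) follows from \eqref{E:oracle} with $h=1$. Since $D^{-10}/r=D^{3p-10}/(\delta R)$, hypothesis (3) follows from \eqref{E:phi}, and (4) from the bound on $\|\sigma(u)-1\|$. This completes the proof.
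\end{proof}

\section{Growth in groups satisfying a law}

\subsection{The descent}\label{S:descent}
Propositions~\ref{P:orbit} and~\ref{P:refine} combine into the following step.

\begin{prop}\label{P:step}
There are $c\in(0,1)$ and $B\geq1$, depending only on $w$, and $D_0>1$, depending also on $G$ and $S$, with the following property. Let $D\geq D_0$ and $R\geq D^B$. If $G$ has an essential $R$-representation of dimension at most $D$, then it has an essential $(R/D^B)$-representation of dimension at most $D^{1-c}$.\qed
\end{prop}

\begin{proof}[Proof of Theorem~\ref{T:rep}]
Let $\beta=c/(2B)$. By \eqref{E:gap}, it suffices to exclude essential $R$-representations of dimension at most $D=R^\beta$, for $R$ large. Given one, apply Proposition~\ref{P:step} with the parameters $D^{(1-c)^k}$, $k=0,1,\dots$, as long as they are at least $D_0$. In total $R$ is divided by at most $D^{B/c}=\sqrt R$. Since $\sqrt R\geq D^B$, each application is legitimate. We reach an essential $\sqrt R$-representation of dimension at most $D_0$.

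If this happened for arbitrarily large $R$, a limit would be a non-trivial finite-dimensional representation of $G$. Finitely generated linear groups are residually finite by Mal'cev's theorem. So $G$ would have a non-trivial finite quotient.
\end{proof}

\subsection{Growth estimates}

\begin{proof}[Proof of Theorem~\ref{T:nofinite}]
Let $F$ be the free group on $V$. Let $\beta_0$ be the exponent of Theorem~\ref{T:rep}, and put $\beta=\min\{\beta_0/4,1/68\}$. Suppose that $|\overline V{}^r|\leq\exp(r^\beta)$ in a non-trivial quotient of $G$. Equality in this quotient is a local quotient of $G$ of radius $r$. Apply Proposition~\ref{P:local} with $D=r^{2\beta}$ and $\alpha=1/16$. We obtain an essential $\sqrt r$-representation of $G$ of dimension at most $(\sqrt r)^{\beta_0}$. This contradicts Theorem~\ref{T:rep} once $r$ is large in terms of $G$ and $V$.
\end{proof}

To pass to arbitrary groups we use two further results. The first is a special case of a theorem of Eberhard, Maini, Sabatini and Tracey.

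\begin{thm}[{\cite[Theorem~1.10]{EMST}}]\label{T:emst}
For every $M$ there is $\beta>0$ with the following property. Let $G$ be a finitely generated residually finite group, such that all non-abelian composition factors of its finite quotients have order at most $M$. If its balls of radius $r$ have at most $\exp(r^\beta)$ elements for all large $r$, then $G$ is virtually nilpotent.
\end{thm}

\begin{thm}[Rosset \cite{Rosset}]\label{T:rosset}
Let $G$ be a finitely generated group of subexponential growth and $N$ a normal subgroup. If $G/N$ is soluble, then $N$ is finitely generated.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The reduction follows Bajorska and Macedo\'nska \cite{BM}. Let $M$ bound the orders of the simple groups in Theorem~\ref{T:jones}. Choose $\beta<1$ strictly smaller than the exponents of Theorems~\ref{T:nofinite} and~\ref{T:emst}.

Let $G=\langle V\rangle$, and let $N$ be the intersection of its subgroups of finite index. By Theorem~\ref{T:emst}, the group $G/N$ is virtually nilpotent. Theorem~\ref{T:rosset}, applied to a subgroup of finite index, shows that $N$ is finitely generated.

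If $N$ had a proper subgroup of finite index, it would have a proper characteristic subgroup $N'$ of finite index. The finitely generated group $G/N'$ would be finite-by-(virtually nilpotent), hence residually finite. This would force $N\subset N'$. So $N$ has no non-trivial finite quotient.

For some constant $C$ and all large $r$, the balls of radius $r$ in $N$ have at most $\exp((Cr)^\beta)$ elements. By Theorem~\ref{T:nofinite}, $N$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:burnside}]
By the solution of the restricted Burnside problem \cite{Zel1,Zel2}, the free Burnside group of rank $m$ and exponent $n$ has a smallest subgroup $G$ of finite index. It is finitely generated and has no non-trivial finite quotient. The elements of a fixed finite symmetric generating set of $G$ are positive words of length at most some $k$ in the free generators.

Map the free generators onto $V$. If $\langle V\rangle$ is infinite, the image of $G$ is non-trivial. By Theorem~\ref{T:nofinite}, the union of the sets $V^j$ with $0\leq j\leq kr$ has at least $\exp(r^\beta)$ elements, for $r$ large in terms of $m$ and $n$. As $|V^j|$ is non-decreasing, $|V^{kr}|\geq\exp(r^\beta)/(kr+1)$. The corollary follows with exponent $\beta/2$.
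\end{proof}

\end{document}
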